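\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Petri's conjecture at special curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pairs (curve of genus $g$, line bundle) at which the higher Petri map
$\mu_{k-1}$ has a kernel are shown to depend on exactly $3g-2-2k$ parameters,
for all $k\geq 1$ and $g\geq 2k+1$. In particular, on the general curve of any
subvariety of codimension $c$ in the moduli space, the line bundles violating
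Petri's condition form a set of dimension less than $c$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a compact Riemann surface of genus $g\geq 2$. A line bundle $L$ on
$C$ satisfies Petri's condition if the multiplication map
\begin{equation*}
\mu_0:H^0(L)\otimes H^0(\omega_C\otimes L^\vee)\rightarrow H^0(\omega_C)
\end{equation*}
is injective. Petri's conjecture, proved by Gieseker \cite{Gi}, says that on a
general curve every $L$ does so. This paper measures how badly the statement
can fail on a curve which is not general.

The map $\mu_0$ is the first of a sequence. Let $\Delta\subset C\times C$ be
the diagonal and put
\begin{equation*}
R_k(L)=H^0\left(C\times C,\ \left(L\boxtimes(\omega_C\otimes L^\vee)\right)(-k\Delta)\right).
\end{equation*}
Restriction to $\Delta$ gives the higher Petri maps
\begin{equation*}
\mu_k:R_k(L)\rightarrow H^0(\omega_C^{k+1}),\qquad \ker\mu_k=R_{k+1}(L).
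\end{equation*}
Up to a constant, $\mu_k(\sum s_i\otimes t_i)=\sum t_i\,d^ks_i$. The space
$R_1(L)$ controls the deformations of $L$ with its sections when $C$ is fixed,
and $R_2(L)$ controls them when $C$ moves as well \cite{AC}. Let $\Pic^d_g$ be
the moduli space, of dimension $4g-3$, of pairs $(C,L)$ with $\deg L=d$, and
consider its closed subsets
\begin{equation*}
\cP^k_{g,d}=\left\{(C,L):R_k(L)\neq 0\right\}.
\end{equation*}

\begin{theorem}\label{main}
For all $g\geq 2$, all $d$ and all $k\geq 1$, every component of $\cP^k_{g,d}$
has dimension at most
\begin{equation*}
3g-2-2k.
\end{equation*}
If $g\geq 2k+1$ this bound is attained for $d=g-1$. If $g\leq 2k$ then
$\cP^k_{g,d}$ is empty.
\end{theorem}

The case $k=1$ says that Petri's condition holds at the general member of
\emph{any} irreducible family of pairs $(C,L)$ with at least $3g-3$ moduli. It
does not matter whether the moduli belong to the curve or to the line bundle.
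Petri's conjecture is the case in which they all belong to the curve. Put
another way, if $C$ is general in a subvariety of codimension $c$ in $\M_g$,
the line bundles violating Petri's condition form a set of dimension at most
$c-1$.

In \S\ref{BN} we deduce that on such a curve $W^r_d(C)$ is reduced of the
expected dimension $\rho$ if $\rho\geq c$, and is normal and irreducible if
$\rho>c$. The case $k=2$ bounds the singularities of the universal
Brill-Noether variety. For $r+1$ and $g-d+r$ greater than $\sqrt g$ we also find
the dimension of that variety to within $2\sqrt g$.

After Gieseker, proofs of Petri's conjecture were given by Eisenbud and Harris
\cite{EH1} and by Lazarsfeld \cite{La}. Clemens \cite{Cl}, following a
suggestion of Arbarello, Cornalba, Griffiths and Harris, approaches it by way of
the vanishing of the higher maps $\mu_k$ at the general curve. Theorem
\ref{main} is a sharp quantitative form of that vanishing. For special curves
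there are the classical bounds of Martens and Mumford \cite[IV.5]{ACGH}. The
curves carrying a $g^r_d$ are known to have codimension $-\rho$ when
$-3\leq\rho\leq-1$ \cite{EH3,Ed,St}, and various divisors of curves violating
Petri's condition have been found \cite{Fa,BS}. See \cite{Vo} for a recent
survey. The obstacle in higher codimension is that a subvariety of $\M_g$ need
not specialize to any of the curves used in \cite{Gi,EH1,La}.

Our proof lets the subvariety choose its own degeneration. Suppose that
$Z\subset\Pic^d_g$ has image $S$ of codimension $c\leq g-2$ in $\M_g$, and that
its general fiber $F$ has dimension $f$. There are three steps.

\begin{enumerate}
\item The closure of $S$ contains a chain of at least $g-c$ smooth curves
$X_i$, on which the two nodes of any component differ by a non-torsion class
(Theorem \ref{chain}). We know nothing else about the $X_i$, but their genera
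satisfy $\sum(h_i-1)\leq c$.

\item A computation with Schiffer variations shows that the class of $F$ is a
multiple of a power of the theta class. We may therefore distribute the $f$
parameters of $F$ among the Jacobians of the $X_i$ in any way we like
(Proposition \ref{distribute}).

\item A line bundle which moves with $h_i-1$ parameters on $X_i$ behaves like a
line bundle on an elliptic curve, however special $X_i$ is. When it has fewer
parameters the loss can be bounded (Lemmas \ref{end} and \ref{middle}).
\end{enumerate}

The extremal example is simple. Let $C$ be hyperelliptic, and let
$\sigma_0,\sigma_1$ span the sections of its $g^1_2$, which we call $H$. Let
$D$ be an effective divisor of degree $g-1-2k$, with conjugate $D'$. If
$L=H^k(D)$ then $\omega_C\otimes L^\vee=H^k(D')$, and
\begin{equation}\label{example}
(\sigma_0\otimes\sigma_1-\sigma_1\otimes\sigma_0)^k\cdot(s_D\otimes s_{D'})\in R_k(L).
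\end{equation}
These pairs depend on $(2g-1)+(g-1-2k)=3g-2-2k$ parameters.

The method of following a tensor along a chain is due to Eisenbud and Harris
\cite{EH1} and Welters \cite{We}. We use it in essentially the form given by
Pflueger \cite{Pf}, who allows components of any genus. The first step was
suggested by the relations of Liu and Pandharipande \cite{LP}, which express
high powers of $\psi$-classes in terms of reducible curves. The second is in
the tradition of the infinitesimal study of endomorphisms of Jacobians in
\cite{CGT}. The proof of Theorem \ref{main} assumes neither Gieseker's theorem
nor the results of \cite{Cl}.

We work over $\mathbb{C}$, and cycle classes have rational coefficients.

\section{Subvarieties of the moduli space and their degenerations}

\subsection{Review of the Hodge and theta classes}

Let $(C,p,q)$ denote a point of $\Mb_{g,2}$. Let $\mathbb{E}$ be the Hodge
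bundle and $\lambda_g=c_g(\mathbb{E})$, and let $\psi_p,\psi_q$ be the cotangent
classes. Let $\delta$ be the sum of the boundary divisors whose general member
has two components, with $p$ on one and $q$ on the other.

Over the curves of compact type the Jacobians form a principally polarized
abelian scheme. Let $\Theta$ be its symmetric theta class, trivialized along the
zero section. Let $\sigma$ be the section given by $\cO(p-q)$, twisted to have
degree zero on each component. On $\Mb_{g,2}$ we put
\begin{equation}\label{theta}
\theta=\tfrac12\left(\psi_p+\psi_q-\delta\right).
\end{equation}
We shall use five known facts.

\begin{enumerate}
\item[(a)] Over the curves of compact type, $\theta=\sigma^*\Theta$. This holds
for all $g\geq1$ \cite{Ha,GZ}.

\item[(b)] The class $\lambda_g$ vanishes on any family of stable curves having
no member of compact type \cite[\S0]{FP}. So $\lambda_g$ annihilates every Chow
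class whose restriction to the compact type locus is zero.

\item[(c)] On a principally polarized abelian scheme of relative dimension $h$
over a smooth quasi-projective base, $\Theta^{h+1}=0$ in the Chow ring. Indeed
pull-back under multiplication by $N$ multiplies this class by $N^{2h+2}$,
whereas its eigenvalues are of the form $N^i$ with $i\leq 2h$ \cite{DM}.

\item[(d)] The classes $\psi_p,\psi_q$ are nef, and are big on every
irreducible subvariety not contained in the boundary \cite[Theorem 0.4]{Ke}.

\item[(e)] Let a family of stable curves over a smooth projective variety be of
compact type outside a normal crossing divisor. Then the Chern forms of the
Hodge metric on $\mathbb{E}$ are integrable, and define closed currents which
represent the Chern classes of $\mathbb{E}$ (see \cite[\S5]{CKS} or
\cite[\S5]{Ko}).
\end{enumerate}

We also need the shape of the top Chern form. At a point of compact type, a
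form $\eta\in H^0(\omega_C)$ defines a linear map
\begin{equation*}
a_\eta:\xi\mapsto\xi\cdot\eta\in H^1(\cO_C)
\end{equation*}
on the tangent space of the base. Let $\mathrm{vol}$ be the volume form of the
Hodge metric on $H^1(\cO_C)$, and let $d\gamma$ be Gaussian measure on
$H^0(\omega_C)$. Then, up to a positive constant,
\begin{equation}\label{gauss}
c_g(\mathbb{E})=\int a_\eta^*(\mathrm{vol})\,d\gamma(\eta).
\end{equation}
To see this, write the differential of the period map in a unitary frame as a
symmetric matrix $(\alpha_{ij})$ of $(1,0)$-forms. By Griffiths' formula
\cite{Gr} the curvature matrix of $\mathbb{E}$ is
$\left(\sum_m\alpha_{im}\wedge\overline{\alpha}_{jm}\right)$. The coordinates of
$a_\eta$ are the forms $\sum_m\alpha_{im}\eta_m$, and Wick's formula for
Gaussian moments turns the integral in (\ref{gauss}) into the determinant of
the curvature matrix. In particular the form $c_g(\mathbb{E})$ is strongly
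semipositive.

\subsection{An intersection number}

Fix an ample divisor $A$ on $\Mb_{g,2}$.

\begin{definition}
For an irreducible closed subvariety $T\subset\Mb_{g,2}$ of dimension
$t\geq 2g$, put
\begin{equation*}
I(T)=\int_T\lambda_g\,\theta^g\,A^{t-2g}.
\end{equation*}
\end{definition}

Only the sign of $I(T)$ will matter. We may compute it on any smooth projective
variety $\tilde T$ which is generically finite over $T$ and carries the
corresponding family of stable curves. Let $T^\circ\subset\tilde T$ be the
compact type locus, and $J\rightarrow T^\circ$ the family of Jacobians.

The variety $J$ is foliated by the local holomorphic sections which have
constant coordinates in $H_1(C,\mathbb{R})/H_1(C,\mathbb{Z})$. Projecting
$d\sigma$ along this foliation to the tangent space of the fiber, we obtain at
each point of $T^\circ$ a complex-linear map $b$ from the tangent space to
$H^1(\cO_C)$.

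\begin{lemma}\label{nonneg}
i) $I(T)\geq 0$.

ii) If at some point of $T^\circ$ there is an $\eta$ for which $(a_\eta,b)$ maps
onto $H^1(\cO_C)\oplus H^1(\cO_C)$, then $I(T)>0$.
\end{lemma}

\begin{proof}
By (b) we may assume that $T^\circ\neq\emptyset$. Choose a divisor $A'$ on
$\tilde T$ and an integer $m>0$ such that $m(\Theta+A')$ embeds $J$ in a
projective space, and let $\Omega$ be the Fubini-Study form. Let $\Omega_A$ be
the semipositive form on $\tilde T$ obtained in the same way from $A$. It is
positive on a dense open set.

For $N\geq 1$, the map of $T^\circ$ to projective space given by the section
$N\sigma$ extends to a normal crossing compactification of $T^\circ$ which
dominates $\tilde T$. The hyperplane class pulls back to $m(N^2\theta+A')$ plus a
divisor disjoint from $T^\circ$. So by (b) and (e)
\begin{equation}\label{integral}
m^g\int_{\tilde T}\lambda_g\,(N^2\theta+A')^gA^{t-2g}
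=\int_{T^\circ}c_g(\mathbb{E})\wedge\left((N\sigma)^*\Omega\right)^g\wedge\Omega_A^{t-2g}.
\end{equation}
The integrand on the right is non-negative. Dividing by $N^{2g}$ and letting
$N\rightarrow\infty$ proves i).

Let $\Omega_0$ be the $(1,1)$-form on $J$ which is the flat K\"ahler form of the
polarization on the fibers and has the leaves of the foliation as its null
directions. Over a relatively compact open set $O\subset T^\circ$ we have
$\Omega\geq\varepsilon\Omega_0$ for some $\varepsilon>0$. Also
$(N\sigma)^*\Omega_0=N^2\sigma^*\Omega_0$, and $(\sigma^*\Omega_0)^g$ is a
positive multiple of $b^*(\mathrm{vol})$. Hence (\ref{integral}) is at least a
fixed positive multiple of
\begin{equation*}
N^{2g}\int_O c_g(\mathbb{E})\wedge b^*(\mathrm{vol})\wedge\Omega_A^{t-2g}.
\end{equation*}
By (\ref{gauss}) this last integral is positive if $O$ contains a point as in
ii).
\end{proof}

\begin{lemma}\label{positive}
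Let $S\subset\M_g$ be irreducible of codimension $c\leq g-1$, and let $T$ be the
closure in $\Mb_{g,2}$ of its preimage in $\M_{g,2}$. Then $I(T)>0$.
\end{lemma}

\begin{proof}
Fix a general curve $C$ of $S$. The conormal space of $S$ at $C$, computed in
the universal deformation, is a subspace $Q\subset H^0(\omega_C^2)$ of
dimension $c$. The cotangent space of $T$ at $(C,p,q)$ is
$H^0(\omega_C^2(p+q))/Q$, and the transpose of $a_\eta$ is multiplication by
$\eta$.

We next compute the transpose of $b$. Let $\Gamma$ be a path from $q$ to $p$.
There is a unique class in $H_1(C,\mathbb{R})$ having the same integrals as
$\Gamma$ against holomorphic forms. Write its Hodge decomposition as
$u+\bar u$, where $\bar u$ annihilates the holomorphic forms. The annihilator
of $H^0(\omega_C)$ in $H_1(C,\{p,q\};\mathbb{C})$ is
\begin{equation*}
H^1(\cO_C(-p-q))^\vee=H^0(\omega_C(p+q)).
\end{equation*}
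In this way $\bar u$ becomes a holomorphic form, while
\begin{equation*}
\varphi_0=\Gamma-u\qquad\text{and}\qquad\varphi=\varphi_0-\bar u
\end{equation*}
become forms with non-zero residues at $p$ and $q$. Both $u$ and $\varphi_0$
depend holomorphically on $(p,q)$.

Let $\xi$ be a tangent vector to $T$, and extend $\zeta\in H^0(\omega_C)$ to a
local section of $\mathbb{E}$. By the definition of $b$, the number
$\langle b(\xi),\zeta\rangle$ is the derivative along $\xi$ of the integral of
$\zeta$ over the flat continuation of $\Gamma-u-\bar u$. Up to a universal
constant this derivative is
$\langle\xi\cdot\zeta,\varphi\rangle=\langle\xi,\varphi\zeta\rangle$. So the
transpose of $b$ is multiplication by $\varphi$. By Lemma \ref{nonneg} it is
enough to find $p,q,\eta$ satisfying the open condition that
\begin{equation}\label{inj}
\begin{array}{c}
H^0(\omega_C)\oplus H^0(\omega_C)\oplus Q\rightarrow H^0(\omega_C^2(p+q))\\
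(\zeta_1,\zeta_2,\kappa)\mapsto\eta\zeta_1+\varphi\zeta_2+\kappa
\end{array}
\end{equation}
is injective.

We first achieve this with some other form $\varphi'$, having the same residues,
in place of $\varphi$. Let $D$ be a general effective divisor of degree $g-1$,
and let $p,q$ be general. Then $\omega_C(p+q-D)$ is a general line bundle of
degree $g+1$, so it defines a pencil without base points. This pencil is
spanned by a holomorphic form $\eta$ and a form $\varphi'$ with poles. Suppose
that $\eta\zeta_1+\varphi'\zeta_2+\kappa=0$. Then $\kappa$ vanishes on $D$, and
$\kappa=0$ because $c\leq g-1$. By the base-point-free pencil trick
$(\zeta_1,\zeta_2)$ comes from $H^0(\cO_C(D-p-q))=0$.

Keep this $\eta$ and let $(p,q)$ vary in a small polydisk. We have shown that
some maximal minor $P(p,q,\zeta)$ of (\ref{inj}), formed with
$\varphi_0(p,q)-\zeta$ in place of $\varphi$, is not identically zero. It is
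holomorphic in $(p,q)$ and polynomial in $\zeta\in H^0(\omega_C)$. Suppose that
$P(p,q,\bar u(p,q))$ vanishes identically. Since $\bar u$ is antiholomorphic,
\begin{equation*}
P\left(p,q,\bar u(p',q')\right)\equiv 0
\end{equation*}
for independent $(p,q)$ and $(p',q')$. Continuing $p'$ around the loops of $C$,
we find that $P(p,q,\cdot)$ vanishes on a translate of a full lattice in
$H^0(\omega_C)$. Such a set is Zariski dense, which is a contradiction.
\end{proof}

\subsection{Degeneration to chains}

\begin{definition}
A \emph{non-torsion chain} of length $\ell$ is a stable curve obtained from
smooth two-pointed curves $(X_i,p_i,q_i)$, $1\leq i\leq\ell$, of genera
$h_i\geq1$ by identifying $q_i$ with $p_{i+1}$, where no $p_i-q_i$ is a torsion
class on $X_i$. Its marked points, when we need them, are $p=p_1$ and
$q=q_\ell$.
\end{definition}

\begin{lemma}\label{ischain}
If $I(T)>0$, a very general point of $T$ is a non-torsion chain.
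\end{lemma}

\begin{proof}
The general point is of compact type by (b). Choose $\tilde T$ so that the
components $X_v$ and the nodes of the generic curve are individually defined
over it. Over $T^\circ$ the Jacobian is then the product of abelian schemes
$J_v$, of relative dimensions $h_v$, and $\sigma=(\sigma_v)$. If $X_v$ lies on
the path from $p$ to $q$, then $\sigma_v$ is the difference of the points where
the path enters and leaves it. Otherwise $\sigma_v=0$.

On $T^\circ$ we have $\theta=\sum\theta_v$ with
$\theta_v=\sigma_v^*\Theta_v$, and $\theta_v^{h_v+1}=0$ by (c). Suppose that
$\sigma_v$ is a torsion section for some $v$ with $h_v>0$. Then $\theta_v=0$.
Since $\sum h_v=g$, it follows that $\theta^g=0$ on $T^\circ$, and $I(T)=0$ by
(b).

So every component of positive genus lies on the path, and at a very general
point its $\sigma_v$ is not torsion. Components off the path would form trees of
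rational curves without marked points, which stability forbids. A rational
component on the path would then have only two special points, so there is none.
\end{proof}

\begin{lemma}\label{step}
If $I(T)>0$ and $\dim T>2g$, then $T$ contains an irreducible divisor $T_1$ with
$I(T_1)>0$ whose general curve has more nodes than that of $T$.
\end{lemma}

\begin{proof}
Let $t=\dim T$. By Lemma \ref{ischain}, $T$ is the image under the finite gluing
map of an irreducible variety
\begin{equation*}
T'\subset\Mb_{h_1,2}\times\cdots\times\Mb_{h_\ell,2}
\end{equation*}
whose general point consists of smooth curves. Let $\Psi$ be the sum of the
$2\ell$ cotangent classes, and let $\delta'$ be the sum of the divisors $\delta$
of the factors. Applying (a) to $\Mb_{g,2}$ and to each factor gives
$2\theta=\Psi-\delta'$ over the compact type locus. By (b) and (c) we have
$\lambda_g\theta^{g+1}=0$. Therefore
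\begin{equation}\label{split}
\int_{T'}\lambda_g\theta^g\,\delta'\,A^{t-2g-1}=\int_{T'}\lambda_g\theta^g\,\Psi\,A^{t-2g-1}.
\end{equation}
By (d) and Kodaira's lemma, on the image of $T'$ in each factor the class
$\psi_p+\psi_q$ is ample plus effective. Pulling back and adding, we can write
$m\Psi=A+G$ on $T'$, with $m>0$ and $G$ effective. By Lemma \ref{nonneg}i) the
components of $G$ contribute non-negatively to the right side of (\ref{split}),
and $A$ contributes a positive multiple of $I(T)$. So the left side is
positive. Since $\delta'$ restricts to an effective divisor on $T'$, the image
$T_1$ of one of its components has $I(T_1)>0$.
\end{proof}

\begin{theorem}\label{chain}
Let $S\subset\M_g$ be irreducible of codimension $c\leq g-1$. Then its closure in
$\Mb_g$ contains a non-torsion chain of length $\ell\geq g-c$. Equivalently,
\begin{equation*}
\sum\nolimits_i(h_i-1)\leq c.
\end{equation*}
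\end{theorem}

\begin{proof}
The variety $T$ of Lemma \ref{positive} has dimension $2g+(g-1-c)$. Apply Lemma
\ref{step} $g-1-c$ times, apply Lemma \ref{ischain}, and forget the marked
points.
\end{proof}

\subsection{Schiffer variations and Hodge classes}

\begin{lemma}\label{hodge}
Consider a family of smooth curves whose Kodaira-Spencer map at $C$ has image
$U\subset H^1(T_C)$ of codimension $c\leq g-2$. A real cohomology class $\alpha$
on the Jacobian of $C$ which stays of type $(m,m)$ in the family is a multiple
of $\Theta^m$.
\end{lemma}

\begin{proof}
Put $H=H^1(C,\mathbb{C})$, so that $\alpha\in\bigwedge^{2m}H$. Let
$\mathfrak{g}\subset\mathfrak{sp}(H)$ be the Lie algebra annihilating $\alpha$.
It is stable under conjugation. Identify $\mathfrak{gl}(H^{1,0})$ with the
subalgebra of $\mathfrak{sp}(H)$ preserving the Hodge decomposition. By Schur's
lemma its invariants in $\bigwedge^mH^{1,0}\otimes\bigwedge^mH^{0,1}$ are the
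multiples of $\Theta^m$. So it suffices to prove that
$\mathfrak{gl}(H^{1,0})\subset\mathfrak{g}$.

Let $\xi\in U$ act by cup product on $H^{1,0}$ and by zero on $H^{0,1}$. The
hypothesis on $\alpha$ gives $\xi\in\mathfrak{g}$, and so
$\bar\xi\in\mathfrak{g}$. Since cup product with $\xi$ is symmetric, $\bar\xi$ is
the adjoint of $\xi$ for the Hodge metric. From $\xi^2=\bar\xi^2=0$ we get
\begin{eqnarray*}
\left[[\bar\xi,\xi],\ \xi(\bar\xi\xi)^n\right]&=&-2\,\xi(\bar\xi\xi)^{n+1},\\
\left[\bar\xi,\ \xi(\bar\xi\xi)^n\right]&=&(\bar\xi\xi)^{n+1}-(\xi\bar\xi)^{n+1}.
\end{eqnarray*}
Thus $\mathfrak{g}\cap\mathfrak{gl}(H^{1,0})$ contains all positive powers of the
Hermitian operator $\bar\xi\xi$ on $H^{1,0}$. It therefore contains the
orthogonal projection of $H^{1,0}$ onto the orthogonal complement of
$\ker\xi$.

For $x\in C$, the Schiffer variation $\xi_x\in H^0(\omega_C^2)^\vee$ is
evaluation at $x$, defined up to a scalar. Let $x_1,\ldots,x_{c+2}$ be general
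points. Any $c$ of the $\xi_{x_i}$ form a basis of $H^1(T_C)/U$. Hence, for
$n=c+1$ and for $n=c+2$, the space $U$ contains a vector
$\sum_{i\leq n}a_i\xi_{x_i}$ with all $a_i\neq0$. As $n\leq g$, its kernel on
$H^{1,0}$ is
\begin{equation*}
K_n=H^0\left(\omega_C(-x_1-\cdots-x_n)\right).
\end{equation*}
Subtracting the two projections, we see that $\mathfrak{g}$ contains the
orthogonal projection onto the line $K_{c+1}\cap K_{c+2}^{\perp}$.

As $x_{c+2}$ varies these lines span $K_{c+1}$, because a form in $K_{c+1}$
orthogonal to all of them vanishes at every general point. Since $c+1\leq g-1$,
the various spaces $K_{c+1}$ span $H^{1,0}$. The lines form a connected
real-analytic family, so those near any one of them already span $H^{1,0}$. We
can therefore find unit vectors $v_1,\ldots,v_g$ on these lines which form a
basis, no two of them being orthogonal. The projections $v_i\otimes v_i^*$ and
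$v_j\otimes v_j^*$ generate the full Lie algebra $\mathfrak{gl}_2$ of the plane
spanned by $v_i$ and $v_j$. So $\mathfrak{g}$ contains every $v_i\otimes v_j^*$,
and these span $\mathfrak{gl}(H^{1,0})$.
\end{proof}

Let $Z\subset\Pic^d_g$. We call a line bundle on a stable curve $C_0$ a
\emph{limit of $Z$} if it is the central fiber of a line bundle on a
one-parameter smoothing of $C_0$ whose other fibers lie in $Z$.

\begin{proposition}\label{distribute}
Let $Z\subset\Pic^d_g$ be closed and irreducible, with image $S\subset\M_g$ of
codimension $c\leq g-2$, and put $f=\dim Z-\dim S$. Let $C_0=\bigcup X_i$ be a
chain in the closure of $S$. Suppose that
\begin{equation*}
0\leq f_i\leq h_i,\qquad\sum\nolimits_i f_i\leq f.
\end{equation*}
Then there is an irreducible variety $F\subset\prod\Pic(X_i)$, consisting of
limits of $Z$, whose image in $\Pic(X_i)$ has dimension at least $f_i$ for every
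$i$.
\end{proposition}

\begin{proof}
Increasing some $f_i$, we may assume that $\sum f_i=f$. Add a level structure, so
that there is a universal curve, and shrink $S$ until it is smooth and $Z$ is
flat over it. The classes of the fibers of $Z$ are then locally constant. By
Lemma \ref{hodge} they are equal to $a\Theta^{g-f}$, with $a>0$.

Choose a family of stable curves over a smooth pointed curve, with central fiber
$C_0$, which away from the center is pulled back from $S$. Since $C_0$ is of
compact type, the relative Picard scheme of a fixed multidegree is smooth and
proper. The closure in it of the pull-back of $Z$ has a central fiber $F_0$ of
dimension $f$ and of class $a(\sum\Theta_i)^{g-f}$. Hence
\begin{equation*}
F_0\cdot\prod\nolimits_i\Theta_i^{f_i}>0.
\end{equation*}
Some component $F$ of $F_0$ satisfies the same inequality, so its projections
have the required dimensions. Each point of $F_0$ lies on a multisection of the
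closure, and after a base change this multisection comes from a line bundle. So
each point of $F$ is a limit of $Z$.
\end{proof}

\section{Line bundles and the $\mu$-maps on a chain}

\subsection{Tensors with poles}

Let $X$ be a smooth curve of genus $h\geq1$ and $E\subset X$ a finite set. Let
$L$ be a line bundle on $X$ and put $M=\omega_X\otimes L^\vee$. By a
\emph{tensor} on $(X,E,L)$ we mean a non-zero element
\begin{equation*}
B\in H^0(X-E,L)\otimes H^0(X-E,M),
\end{equation*}
all sections being algebraic. We call it a \emph{$k$-tensor} if it vanishes to
order at least $k$ along the diagonal.

Choose a local coordinate at $x\in X$, and local frames of $L$ and $M$. Then $B$
becomes a Laurent series in two variables $z_1,z_2$. We call its non-zero
homogeneous part of lowest degree the \emph{leading form}, and write $\ord_xB$
for that degree. Suppose that
\begin{equation}\label{basis}
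B=\sum b_{ij}\,s_i\otimes t_j,
\end{equation}
where the $s_i$ have distinct orders at $x$, and so do the $t_j$. The leading
monomials of the $s_i\otimes t_j$ are then distinct, so that
\begin{equation*}
\ord_xB=\min\left\{\ord_xs_i+\ord_xt_j:\ b_{ij}\neq0\right\}.
\end{equation*}

\begin{lemma}\label{rank}
Let $B$ be a $k$-tensor and let $w=\ord_xB$. There are integers
$a_0<\cdots<a_k$ such that each $a_i$ is the order at $x$ of a section in
$H^0(X-E,L)$, and each $w-a_i$ is the order at $x$ of a section in
$H^0(X-E,M)$. Moreover $B$ has rank at least $k+1$.
\end{lemma}

\begin{proof}
The leading form is divisible by $(z_1-z_2)^k$. By Vandermonde's determinant, a
non-zero Laurent polynomial with a $k$-fold root at $1$ has at least $k+1$ terms.
So the leading form contains $k+1$ monomials $z_1^{a_i}z_2^{w-a_i}$, and the first
assertion follows from (\ref{basis}). The coefficients in $B$ of the monomials
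$z_1^{a_i}z_2^{w-a_j}$ form a triangular matrix with non-zero diagonal entries,
which proves the second.
\end{proof}

We recall Martens' inequality \cite[IV.5]{ACGH}. Let $F\subset\Pic(X)$ be
irreducible, and suppose that its general member $L$ has $h^0(L)>0$ and
$h^1(L)>0$. The tangent space of $F$ at $L$ annihilates the image of $\mu_0$,
which has dimension at least $h^0(L)+h^1(L)-1$. So
\begin{equation}\label{martens}
\dim F\leq h+1-h^0(L)-h^1(L)=\deg L-2\left(h^0(L)-1\right).
\end{equation}

\begin{definition}
A statement holds for \emph{$f$-general} $L$ if it holds outside a countable
union of subvarieties of $\Pic(X)$ of dimension less than $f$.
\end{definition}

Such a statement holds at a very general point of every irreducible subvariety
of dimension at least $f$. If $f=0$ it holds for all $L$.

\subsection{The two end components}

\begin{lemma}\label{end}
Let $E=\{q\}$ and $k\geq1$. Suppose that either $f=0$ or $0<f\leq h-k$. Then for
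$f$-general $L$, every $k$-tensor $B$ satisfies
\begin{equation*}
\ord_qB\leq 2(h-1-f)-2k.
\end{equation*}
\end{lemma}

\begin{proof}
Put $w=\ord_qB$ and $\nu=2h-2-w$. We must show that $\nu\geq2f+2k$.

Suppose first that $0<f\leq h-k$. We may assume that no twist of $L$ or $M$ by a
multiple of $q$ lies in a variety $W^r_e(X)$ of dimension less than $f$. With
$a_0$ as in Lemma \ref{rank}, the bundle $L(-a_0q)$ has at least $k+1$
independent sections and $M(-(w-a_0)q)$ has at least one. Their degrees $e$ and
$e'$ add up to $\nu$. We have $e'\geq f$, since $\dim W^0_{e'}(X)\leq e'$. If
$e<f+2k$, then $e<h+k$, so all bundles in $W^k_e(X)$ are special. Then
(\ref{martens}) gives $\dim W^k_e(X)\leq e-2k<f$, contrary to assumption. Hence
$e\geq f+2k$, and $\nu\geq 2f+2k$.

Now let $f=0$. Write $B$ as in (\ref{basis}) at $x=q$. Let $a$ and $a'$ be the
least orders at $q$ of the $s_i$ and of the $t_j$ which actually occur, and put
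\begin{equation*}
e=\deg L(-aq),\qquad e'=\deg M(-a'q).
\end{equation*}
The section $s_i$ of order $a$ is paired with some $t_j$, and
$w-a\leq\ord_qt_j\leq\deg M$. So $e\leq\nu$, and likewise $e'\leq\nu$. Now $B$ is
a non-zero holomorphic section of
\begin{equation*}
\left(L(-aq)\boxtimes M(-a'q)\right)(-k\Delta)
\end{equation*}
on $X\times X$. The pull-back of the theta class under $(x,y)\mapsto x+y$ is nef.
It has degree $h$ on the fibers of both projections and degree $4h$ on $\Delta$.
Intersecting it with the divisor of $B$ gives $h(e+e')-4hk\geq0$. So
$\nu\geq2k$.
\end{proof}

\subsection{The middle components}

\begin{lemma}\label{middle}
Let $E=\{p,q\}$, where $p-q$ is not torsion, and let $0\leq f\leq h-1$. For
$f$-general $L$ the following hold.

i) Every tensor $B$ of rank at least $3$ satisfies
\begin{equation*}
\ord_pB+\ord_qB\leq2(h-1-f)-2.
\end{equation*}

ii) If $f=h-1$, every tensor $B$ of rank at least $2$ with $\ord_pB\geq0$
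satisfies $\ord_qB\leq-2$.
\end{lemma}

\begin{proof}
For a non-zero section $s$ of $L$ or $M$ over $X-E$, let $z(s)$ be its number of
zeros in $X-E$. We claim that, for $f$-general $L$,
\begin{equation}\label{zeros}
z(s)\geq f
\end{equation}
for all $s$, and that equality holds for at most one section of $L$ and at most
one section of $M$, up to scalars.

Write $W_n=W^0_n(X)$. A section $s$ of $L$ with orders $a,a'$ at $p,q$ places $L$
in $W_{z(s)}+ap+a'q$. Removing the countably many such translates of the $W_n$
with $n<f$ gives (\ref{zeros}). A translation which preserves $W_f$ also
preserves the theta divisor $W_f+W_{h-1-f}$, and so is trivial. Since $p-q$ is
not torsion, the irreducible $f$-dimensional varieties $W_f+ap+a'q$ are therefore
all distinct. Remove their pairwise intersections, and also the varieties
$W^1_f(X)+ap+a'q$. All of these have dimension less than $f$. For the remaining
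$L$, a section with $z(s)=f$ has its orders $a,a'$ uniquely determined, and it
spans $H^0(L(-ap-a'q))$. The same applies to $M$, and the claim follows.

Two complete flags in a vector space admit a common adapted basis. So we can
write $B$ as in (\ref{basis}) at $p$ and at $q$ simultaneously. The product
$s_it_j$ is a meromorphic one-form, so
\begin{equation}\label{count}
z(s_i)+z(t_j)=2h-2-\ord_p(s_it_j)-\ord_q(s_it_j).
\end{equation}

If the inequality in i) fails, (\ref{count}) gives $z(s_i)+z(t_j)\leq2f+1$
whenever $b_{ij}\neq0$. So in each term of $B$ one of the two factors gives
equality in (\ref{zeros}). The matrix $(b_{ij})$ is then supported on one row and
one column, and has rank at most $2$.

For ii), suppose that $\ord_pB\geq0$ and $\ord_qB\geq-1$. If $b_{ij}\neq0$, the
form $s_it_j$ has at worst one simple pole, so it is holomorphic by the residue
theorem. Then (\ref{count}) gives $z(s_i)+z(t_j)\leq2h-2=2f$. So both factors give
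equality in (\ref{zeros}), and $B$ has rank $1$.
\end{proof}

\subsection{Crossing a node}

The next lemma is a version of the basic inequality of \cite{EH1}; compare
\cite[\S2]{Pf}. The total space of the smoothing is allowed to be singular at the
nodes.

\begin{lemma}\label{node}
Let $(L_1,\ldots,L_\ell)$ be a line bundle on a chain $\bigcup X_i$ which is a
limit of $\cP^k_{g,d}$. Let $E_i\subset X_i$ be the set of nodes. Then there are
$k$-tensors $B_i$ on $(X_i,E_i,L_i)$ such that
\begin{equation}\label{match}
\ord_{q_i}B_i+\ord_{p_{i+1}}B_{i+1}\geq-2,\qquad1\leq i<\ell.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal{L}$ be the line bundle on the smoothing $\mathcal{C}$, let $t$ be a
parameter on the base, and let $\omega$ be the relative dualizing sheaf. Choose a
non-zero element $B$ of $R_k$ on the generic fiber. It is a section of
$\mathcal{L}\boxtimes(\omega\otimes\mathcal{L}^\vee)$ on the fiber square of
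$\mathcal{C}$, meromorphic along $t=0$. Along $(X_i-E_i)^2$ this fiber square is
smooth over the base. So a suitable multiple $t^{-v_i}B$ is regular there and has
a non-zero restriction $B_i$. It is divisible by the $k$-th power of the equation
of the relative diagonal, so $B_i$ is a $k$-tensor.

Near the node $q_i=p_{i+1}$ write $\mathcal{C}$ as $xy=t^m$, where $x$ is a
coordinate on $X_i$. Choose frames of $\mathcal{L}$ and
$\omega\otimes\mathcal{L}^\vee$ whose product is $dx/x=-dy/y$. In these frames $B$
has Laurent expansions
\begin{equation*}
B=\sum b_{rs}(t)\,x_1^rx_2^s=\sum b_{rs}(t)\,t^{m(r+s)}\,y_1^{-r}y_2^{-s}.
\end{equation*}
Let $v_{rs}$ be the order of $b_{rs}$ at $t=0$. The monomials of $B_i$ correspond
to the pairs $(r,s)$ which minimize $v_{rs}$. Those of $B_{i+1}$ correspond to
the pairs $(r',s')$ which minimize $v_{r's'}+m(r'+s')$. Comparing the two
conditions gives $r'+s'\leq r+s$. Allowing for the poles of $dx/x$ and $dy/y$, we
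have
\begin{equation*}
\ord_{q_i}B_i=\min(r+s)-1,\qquad\ord_{p_{i+1}}B_{i+1}=-\max(r'+s')-1,
\end{equation*}
and (\ref{match}) follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $Z$ be a component of $\cP^k_{g,d}$, let $S$ be its image in $\M_g$, and put
\begin{equation*}
c=3g-3-\dim S,\qquad f=\dim Z-\dim S.
\end{equation*}
By Lemma \ref{rank} every $L$ in $Z$ has $h^0(L)\geq k+1$ and $h^1(L)\geq k+1$. So
(\ref{martens}) gives
\begin{equation*}
0\leq f\leq g-1-2k.
\end{equation*}
This shows that $\cP^k_{g,d}$ is empty when $g\leq2k$. It also gives the required
bound when $c\geq g-2$. Example (\ref{example}) shows that the bound is attained
when $g\geq2k+1$.

It remains to rule out the possibility that $c\leq g-3$ and
$\dim Z\geq3g-1-2k$, that is,
\begin{equation*}
f\geq c-(2k-2).
\end{equation*}
By Theorem \ref{chain} the closure of $S$ contains a non-torsion chain with
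$\sum(h_i-1)\leq c$, and so with $\ell\geq3$. Choose integers $n_i$ with
$0\leq n_i\leq h_i-1$ such that
\begin{equation*}
\sum\nolimits_in_i=\min\left\{2k-2,\ \sum\nolimits_i(h_i-1)\right\}
\end{equation*}
and
\begin{equation}\label{ends}
n_i\geq\min\{k-1,\ h_i-1\}\qquad\text{for }i=1,\ell.
\end{equation}
This is possible because the two lower bounds in (\ref{ends}) add up to at most
$2k-2$. Put $f_i=h_i-1-n_i$, so that $\sum f_i\leq f$. By (\ref{ends}), for
$i=1,\ell$ we have either $f_i=0$ or $f_i\leq h_i-k$.

Take $F$ as in Proposition \ref{distribute}, and let $(L_1,\ldots,L_\ell)$ be a
very general point of $F$. Then Lemma \ref{end} applies to $L_1$ and $L_\ell$, and
Lemma \ref{middle} applies to the other $L_i$, in each case with the value $f_i$.
Let $B_i$ be the $k$-tensors of Lemma \ref{node}, and write
\begin{equation*}
\alpha_i=\ord_{p_i}B_i,\qquad\beta_i=\ord_{q_i}B_i.
\end{equation*}
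Each $B_i$ has rank at least $k+1$. Lemma \ref{end} gives
\begin{equation}\label{endbounds}
\beta_1\leq2n_1-2k,\qquad\alpha_\ell\leq2n_\ell-2k.
\end{equation}

Suppose that $k=1$. Then all $n_i=0$. From $\beta_1\leq-2$ and (\ref{match}) we
get $\alpha_2\geq0$. Lemma \ref{middle}ii) then gives $\beta_2\leq-2$. Continuing
along the chain we reach $\alpha_\ell\geq0$, which contradicts
(\ref{endbounds}).

Suppose that $k\geq2$. Lemma \ref{middle}i) gives $\alpha_i+\beta_i\leq2n_i-2$
for $1<i<\ell$. Adding these inequalities to (\ref{endbounds}),
\begin{equation*}
\sum_{i=1}^{\ell-1}(\beta_i+\alpha_{i+1})\leq2\sum\nolimits_in_i-4k-2(\ell-2)\leq-2\ell.
\end{equation*}
By (\ref{match}) the left side is at least $-2\ell+2$. This contradiction
completes the proof. \qed

\section{Brill-Noether theory}\label{BN}

Fix $r\geq0$ and $d$ with $g-d+r\geq1$, and put
\begin{equation*}
\rho=g-(r+1)(g-d+r).
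\end{equation*}
Let $\W^r_d\subset\Pic^d_g$ be the locus where $h^0(L)\geq r+1$. Local statements
about it refer to its determinantal structure over the universal deformation of
$C$.

We recall that structure (\cite[Ch.~IV]{ACGH}, \cite[Ch.~XXI]{ACG}). Near
$(C,L)$, the scheme $\W^r_d$ is the inverse image of a generic determinantal
variety of codimension $g-\rho$ under a map $\Phi$ to
$\mathrm{Hom}(H^0(L),H^1(L))$. The map $\Phi$ is a submersion at $(C,L)$ if and
only if $R_2(L)=0$. Its restriction to $\Pic^d(C)$ is a submersion at $L$ if and
only if $R_1(L)=0$. Generic determinantal varieties are normal. Their inverse
images have components of at most the expected codimension, and are
Cohen-Macaulay when they have exactly that codimension.

\begin{theorem}\label{special}
Let $S\subset\M_g$ be any irreducible subvariety of codimension $c$, and let $C$
be a general curve of $S$.

i) For each $k\geq1$, the line bundles on $C$ for which $\mu_{k-1}$ is not
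injective form a set of dimension at most $c+1-2k$. This set is empty if
$c+1-2k<0$.

ii) If $\rho<c$, then $\dim W^r_d(C)\leq c-1$.

iii) If $\rho\geq c$, then $W^r_d(C)$ is reduced, of pure dimension $\rho$.

iv) If $\rho>c$, then $W^r_d(C)$ is normal and irreducible.
\end{theorem}

\begin{proof}
Part i) is Theorem \ref{main}, applied to the part of each $\cP^k_{g,d}$ lying
over $S$. Taking $k=1$, we see that outside a closed set of dimension at most
$c-1$ the scheme $W^r_d(C)$ is normal of dimension $\rho$. This gives ii).

If $\rho\geq c$, no component lies in that closed set. So $W^r_d(C)$ has pure
dimension $\rho$, is Cohen-Macaulay, and is generically reduced. Hence it is
reduced. If $\rho>c$ it is also regular in codimension one, and so is normal. It
is then irreducible, because it is connected \cite{FL}.
\end{proof}

For $k=1$ the bound in i) is attained on every gonality stratum. If $C$ has a
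pencil $H$ of degree $a\leq(g+1)/2$, then
$h^0(\omega_C\otimes H^{-2})\geq g-2a+2$. So $L=H(D)$ violates Petri's condition
for every effective divisor $D$ of degree $g-2a+1$. The $a$-gonal curves have
codimension $g-2a+2$.

\begin{corollary}\label{universal}
i) Outside a closed set of dimension at most $3g-6$, the scheme $\W^r_d$ has pure
dimension $3g-3+\rho$ and is locally the product of a generic determinantal
variety and a smooth variety. In particular it has pure dimension $3g-3+\rho$ if
$\rho\geq-3$, is reduced if $\rho\geq-2$, and is normal if $\rho\geq-1$.

ii) If $\rho\geq0$, then $\W^r_d$ is irreducible.
\end{corollary}

\begin{proof}
For i), take the closed set to be $\cP^2_{g,d}$ and argue as in Theorem
\ref{special}.

If $\rho\geq0$, each component has dimension at least $3g-3$. By Theorem
\ref{main} it contains a point with $R_1(L)=0$. Near such a point $\W^r_d$ is flat
over the moduli space, so the component dominates $\M_g$. There is only one
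dominant component. For $\rho>0$ this follows from Theorem \ref{special}iv) with
$c=0$, and for $\rho=0$ it is a theorem of Eisenbud and Harris \cite{EH2}.
\end{proof}

By ii), the smooth linearly normal curves of degree $d$ and genus $g$ in
$\mathbb{P}^r$, if there are any, form an irreducible family when $\rho\geq0$.
This is the modified assertion of Severi discussed in \cite{BFK}.

Finally, Theorem \ref{main} gives information even when $\rho$ is very negative,
since sections can be traded for parameters.

\begin{theorem}\label{negative}
Let $u,v$ be integers with $1\leq u\leq r+1$, $1\leq v\leq g-d+r$ and $uv>g$.
Then every component of $\W^r_d$ has dimension at most
\begin{equation*}
2g-5+(d-2r)+u+v.
\end{equation*}
In particular, if $d\geq2r$ and both $r+1$ and $g-d+r$ exceed $\sqrt g$, then
\begin{equation*}
2g-1+(d-2r)\ \leq\ \dim\W^r_d\ \leq\ 2g-3+(d-2r)+2\sqrt g.
\end{equation*}
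\end{theorem}

\begin{proof}
Let $Z$ be a component of $\W^r_d$, and put $a=r+1-u$ and $a'=g-d+r-v$. Let $Z'$
consist of the pairs
\begin{equation*}
\left(C,\ L(D'-D)\right),\qquad(C,L)\in Z,
\end{equation*}
where $D$ and $D'$ are effective of degrees $a$ and $a'$. These bundles have
$h^0\geq u$ and $h^1\geq v$. As $uv>g$, they all violate Petri's condition, and
so $\dim Z'\leq3g-4$.

The fibers of $Z'$ over $\M_g$ are proper subvarieties of the Picard varieties,
by (\ref{martens}). A curve generates its Jacobian, so adding or subtracting a
variable point raises the dimension of a proper irreducible subvariety by one.
Hence $\dim Z'=\dim Z+a+a'$, which gives the first assertion.

For the second, take $u=v=\lfloor\sqrt g\rfloor+1$. The lower bound comes from the
bundles $H^r(D)$ on hyperelliptic curves, with $D$ effective of degree $d-2r$.
\end{proof}

\end{document}
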